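\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
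\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

\title[Translates of Frobenius orbits]{Translates of Frobenius orbits and isogeny classes in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over $\overline{\F}_p$ and let $S$ be a finite set of primes different from $p$. We show that the Zariski closure of any set of points of Siegel space which are $S$-isogenous to $A$ is a finite union of closures of orbits of semisimple $S$-adic groups, and that these are Tate-linear when $A$ is ordinary. This is a form of the Andr\'e--Pink--Zannier conjecture over finite fields. As an application we prove, for a prime of degree one and an arbitrary sequence of conductors, the Zariski density of CM points on which Hida's approach to the non-vanishing of Hecke $L$-values modulo $p$ depends. The proof treats Frobenius orbits as translates of one compact orbit, whose limits are unipotent flows.
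\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Let $p$ be a prime, $k=\overline{\F}_p$, and $S$ a non-empty finite set of primes not containing $p$. Two abelian varieties are \emph{$S$-isogenous} if there is an isogeny between them whose degree has all its prime factors in $S$. Fix $N\ge3$ with prime factors in $S$. Let $\cA_{g,N}$ be the moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with level $N$ structure. We are concerned with the following question.

\begin{problem}\label{prob}
Let $\Xi\subset\cA_{g,N}(k)$ be a set of points whose abelian varieties are $S$-isogenous to a fixed one. Describe the irreducible components of the Zariski closure of $\Xi$.
\end{problem}

\noindent One hopes for an answer in three steps:
\begin{enumerate}
\item each component is the closure of a single orbit of a group of Hecke operators;
\item in the ordinary case, each component is linear in Serre--Tate coordinates;
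\item when there is no geometric obstruction, $\Xi$ is dense.
\end{enumerate}
The set $\Xi$ is arbitrary. It is not assumed to have any Hecke symmetry, and this separates Problem~\ref{prob} from the Hecke orbit problem solved by Chai \cite{Ch95}. Two lines of earlier work are closest to ours.
\begin{itemize}
\item In characteristic zero, Problem~\ref{prob} is the $S$-adic case of the Andr\'e--Pink--Zannier conjecture. It was solved by Orr \cite{Orr}, and Richard and Yafaev \cite{RY17} treated it through equidistribution of Galois orbits. Later they dispensed with $S$ \cite{RY21}. These arguments use the complex uniformization.
\item In characteristic $p$, Lam and Shankar \cite{LS} prove an analogue of the conjecture, for all isogenies prime to $p$, when the base point is an ordinary point over a \emph{function field} with big monodromy. They explain that their statement is expected to fail for points over $k$.
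\end{itemize}
For torsion points the situation over $k$ is well understood. The Manin--Mumford statement fails, since all points are torsion, but Boxall \cite{Bo} proved it for points whose order involves only the primes of $S$. In this paper we prove a counterpart of Boxall's theorem for moduli spaces. The starting point is an idea of Shapira and Zheng \cite{SZ}, who study arithmetically related periodic orbits by viewing them as $S$-adic translates of a single orbit.

\subsection{Motivating example}\label{sec:example}
Call a sequence in an irreducible variety \emph{generic} if every proper closed subset contains only finitely many of its terms.

Let $F$ be a totally real field of degree $d$ in which $p$ is unramified. Let $\ell\ne p$ be a prime and let $\fl\mid\ell$ be a prime of $F$ with $F_\fl=\Q_\ell$. By a \emph{Hilbert modular variety} we mean a connected component of the moduli space over $k$ of $\mathfrak c$-polarized abelian $d$-folds with an action of $\cO_F$ and a full level structure, of level at least $3$ and prime to $p\ell$. Here $\mathfrak c$ is any fractional ideal. An \emph{$\fl$-isogeny} is an $\cO_F$-linear isogeny whose kernel is killed by a power of $\fl$.

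\begin{theorem}\label{thm:hilbert}
Let $\cM_1,\dots,\cM_r$ be Hilbert modular varieties and let $A_1,\dots,A_r$ be ordinary abelian $d$-folds over $k$ with an action of $\cO_F$. For $n\ge1$ let $z_{j,n}\in\cM_j(k)$ be a point whose abelian variety $B_{j,n}$ is $\fl$-isogenous to $A_j$. Assume that
\begin{enumerate}[(i)]
\item for each $j$, the sequence $(z_{j,n})_n$ takes every value only finitely often;
\item for $j\ne j'$, the least degree of an $\cO_F$-linear isogeny $B_{j,n}\to B_{j',n}$ tends to infinity with $n$ (it is $\infty$ if there is no such isogeny).
\end{enumerate}
Then the sequence $(z_{1,n},\dots,z_{r,n})$ is generic in $\cM_1\times\dots\times\cM_r$.
\end{theorem}

\begin{remark}
Both conditions are necessary. If (i) fails, infinitely many terms lie in a fibre of a projection, and if (ii) fails, infinitely many lie on an isogeny correspondence. For $F=\Q$ and $r=2$ the theorem says the following. An irreducible plane curve over $k$ which contains infinitely many points $(j(E_1'),j(E_2'))$, with $E_i'$ related to a fixed ordinary curve $E_i$ by an isogeny of $\ell$-power degree, is horizontal, vertical, or a component of a modular correspondence, possibly of level divisible by $p$.
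\end{remark}

\subsection{An application: Hida's CM points}\label{sec:hida}
Keep the notation of \S\ref{sec:example}. Let $E/F$ be a CM extension and let $A$ be an ordinary abelian $d$-fold over $k$ with an action of $\cO_E$. Identify the prime-to-$p$ Tate module of $A$ with $\widehat\cO_E^{(p)}\subset E\otimes\mathbb A_f^{(p)}$. Each compact open $\cO_F$-submodule $\Lambda$ of $E\otimes\mathbb A_f^{(p)}$ is then the Tate module of an abelian variety $A_\Lambda$ in the prime-to-$p$ isogeny class of $A$. We say that $\Lambda$ has \emph{conductor $\fl^c$} if it agrees with $\widehat\cO_E^{(p)}$ away from $\fl$ and the ring of multipliers of $\Lambda_\fl$ is $\cO_{F,\fl}+\fl^c\cO_{E,\fl}$.

\begin{theorem}\label{thm:hida}
Let $t_1,\dots,t_r\in(E\otimes\mathbb A_f^{(p)})^\times$ have $\fl$-components which are pairwise distinct modulo $E^\times F_\fl^\times$. Let $\Lambda_n$ have conductor $\fl^{c_n}$, where $c_n\to\infty$, and let $z_{j,n}\in\cM_j(k)$ be points with abelian varieties $A_{t_j\Lambda_n}$. Then $(z_{1,n},\dots,z_{r,n})$ is generic in $\cM_1\times\dots\times\cM_r$.

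Moreover, let $V_j\to\cM_j^{\ord}$ be finite surjective morphisms with $V_j$ irreducible, and let $v_{j,n}\in V_j(k)$ lie over $z_{j,n}$. Then $(v_{1,n},\dots,v_{r,n})$ is generic in $\prod_jV_j$. In particular, if $f_j$ are regular functions on $V_j$ and $\sum_jf_j(v_{j,n})=0$ for infinitely many $n$, then every $f_j$ is constant.
\end{theorem}

The second part covers higher level structures and Igusa structures. The density of these tuples is the geometric input of Hida's analogue for CM fields \cite{Hi04} of Washington's theorem, which was developed further by Hsieh \cite{Hs}. When $F_\fl=\Q_\ell$, it is used there to show that normalized Hecke $L$-values are prime to $p$ for all but finitely many anticyclotomic twists of $\fl$-power conductor.

Venkatesh pointed out a gap in the proof of density, caused by the fact that the modular tower is not noetherian. Hida \cite{Hi} repaired the proof under the assumption that the set of exponents $c_n$ contains an infinite arithmetic progression. This gives infinitely many good twists, and he records the original claim as an open question. For self-dual characters, Burungale, He, Tian and Ye \cite{BHTY} obtained the non-vanishing by a different method, which works on a definite Shimura set and bypasses the density statement. See \cite{BHTY} also for references on the case $F=\Q$.

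\begin{remark}
Theorem~\ref{thm:hida} proves the density for primes of degree one with no condition on the exponents. It also needs only one point of each conductor, whereas Hida uses a full orbit of a subgroup of the ring class group. The passage from density to $L$-values is the one in \cite{Hi04,Hs}, and we do not repeat it here.
\end{remark}

\subsection{Closures of subsets of isogeny classes}
We turn to the main results. Put $\Q_S=\prod_{\ell\in S}\Q_\ell$. The group $\GSp_{2g}(\Q_S)$ acts on the right on the tower $X$ of all $S$-power level structures over $\cA_{g,N}$. For a semisimple group $\mathbf H$ over $\Q_\ell$, let $\mathbf H(\Q_\ell)^+$ be the subgroup generated by the unipotent elements. For an irreducible subvariety $Z\subset\cA_{g,N}$, let $\mathbf M_\ell$ be the identity component of the Zariski closure of the geometric $\ell$-adic monodromy group of the smooth locus $Z^{\sm}$. This group is semisimple.

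\begin{theorem}\label{thm:orbit}
Let $A$ be any abelian variety of dimension $g$ over $k$. Let $\Xi\subset\cA_{g,N}(k)$ be a set of points whose abelian varieties are $S$-isogenous to $A$, and let $Z$ be an irreducible component of the Zariski closure of $\Xi$. Then there are a point $x\in X(k)$ lying over $\Xi\cap Z^{\sm}$ and connected normal subgroups $\mathbf H_\ell\lhd\mathbf M_\ell$ $(\ell\in S)$ such that $Z$ is the Zariski closure of the image of the orbit
\[
xH,\qquad H=\prod_{\ell\in S}\mathbf H_\ell(\Q_\ell)^+ .
\]
Here $\mathbf M_\ell$ is embedded in $\Sp_{2g}$ by the level structure of $x$.
\end{theorem}

The formal completion of $\cA_{g,N}$ at an ordinary point is a formal torus, the Serre--Tate torus \cite{Ka}. Following Chai \cite{Ch03}, a generically ordinary irreducible subvariety is \emph{Tate-linear} if its completion at every smooth ordinary point is a formal subtorus.

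\begin{theorem}\label{thm:linear}
If $A$ is ordinary, then every component $Z$ in Theorem~\ref{thm:orbit} is Tate-linear.
\end{theorem}

\begin{corollary}\label{cor}
Let $A$ be ordinary and let $Z$ be as in Theorem~\ref{thm:orbit}.
\begin{enumerate}[(a)]
\item If $\mathbf M_\ell=\Sp_{2g}$ for all $\ell\in S$, then $Z$ is a connected component of $\cA_{g,N}$.
\item If $p$ is odd and $Z$ lies in the reduction of a product of $\mathrm{GSpin}$ Shimura varieties embedded in Siegel space, then $Z$ is a component of the reduction of a Shimura subvariety.
\end{enumerate}
\end{corollary}

For example, if $g\ge2$, a curve in $\cA_{g,N}$ with monodromy $\Sp_{2g}$ meets every ordinary $S$-isogeny class in a finite set.

\begin{remark}
Chai \cite{Ch03} conjectured that every Tate-linear subvariety is a component of the reduction of a Shimura subvariety. We do not prove this conjecture. So in general our answer to Problem~\ref{prob} identifies the components as Tate-linear orbit closures, and it identifies them as Shimura subvarieties only in the cases of Corollary~\ref{cor} and Theorem~\ref{thm:hilbert}.
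\end{remark}

\subsection{About the proof of the main Theorem~\ref{thm:orbit}}
The argument has two parts:
\begin{enumerate}[(i)]
\item show that the limit of a sequence of Frobenius orbits is invariant under a unipotent flow;
\item show that the unipotent flows preserving a component account for all of it.
\end{enumerate}
In the tower, the Frobenius orbit of a point in the isogeny class of $A$ is an orbit of a conjugate of one fixed compact group. In \cite[\S4]{SZ} it is shown that unbounded conjugates of a compact $\ell$-adic group have a full one-parameter unipotent subgroup in their limit, and this is used to give invariance of a limit measure. We have no measures, but the same mechanism gives invariance of a Zariski closure (Proposition~\ref{prop:inv}). The elements of Frobenius that we use tend to the identity, so they preserve each individual component at each finite level. This is how the difficulty noticed by Venkatesh is avoided. The use of high powers of Frobenius to produce a symmetry is also the principle of \cite{Bo}.

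For (ii), the place of Ratner's theorem is taken by the semisimplicity of monodromy and a theorem of Tits on open subgroups. The link between Hecke symmetry and monodromy goes back to Chai \cite{Ch05}. We set up the towers in \S\ref{sec:towers}, collect the group theory in \S\ref{sec:groups}, and prove Theorem~\ref{thm:orbit} in \S\ref{sec:rigid}.

Theorem~\ref{thm:linear} is proved in \S\ref{sec:linear}. Linearity of Hecke-invariant subvarieties is usually derived from Chai's rigidity theorem at a well-chosen point, as in \cite{vH,LS}. Having a dense orbit, we can use instead that a formal torus acts on the Igusa tower and commutes with the Hecke operators. The applications are deduced in \S\ref{sec:apps}.

\section{Hecke towers}\label{sec:towers}

\subsection{The two towers}
Everything in \S\S\ref{sec:towers}--\ref{sec:linear} applies to both of the following situations.

\smallskip\noindent\emph{The Siegel tower.} A point of $X$ is a triple $(B,\lambda,\eta)$ up to $S$-isogeny. Here $\lambda$ is a polarization whose degree is a unit in $\Z[1/S]$, taken up to positive units of $\Z[1/S]$, and $\eta:\Q_S^{2g}\to V_SB$ is a symplectic similitude onto the rational $S$-adic Tate module. The group $G=\GSp_{2g}(\Q_S)$ acts by $\eta\mapsto\eta\circ h$. We let $K$ be the principal congruence subgroup of level $N$, so that $X/K=\cA_{g,N}$. We fix $A$, put $V=V_SA$, and let $X_A\subset X(k)$ be the set of points $S$-isogenous to $A$.

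\smallskip\noindent\emph{The Hilbert tower.} Here $S=\{\ell\}$. Over each of $r$ moduli spaces as in \S\ref{sec:example}, take the scheme of isomorphisms $\eta_j:\Z_\ell^2\to T_\fl B_j$, and let $X$ be the product. We put $K=\GL_2(\Z_\ell)^r$. The group $G=\{h\in\GL_2(\Q_\ell):\det h\in\Z_\ell^\times\}^r$ acts: one replaces $B_j$ by the $\fl$-isogenous variety with Tate module $\eta_jh_j\Z_\ell^2$. We fix $A=A_1\times\dots\times A_r$, put $V=\bigoplus_jV_\fl A_j$, and let $X_A$ be the set of points with $B_j$ $\fl$-isogenous to $A_j$ for all $j$.

\smallskip
In both cases $G=\prod_{\ell\in S}G_\ell$ is a closed subgroup of some $\GL_n(\Q_S)$, and $X$ and the action of $G$ are defined over a finite field. For an open subgroup $K'\subset K$, the quotient $X_{K'}=X/K'$ is a finite \'etale cover of $X_K$, and $X=\varprojlim X_{K'}$. The projection $\varpi:X\to X_K$ is a $K$-torsor. Unipotent elements of $G$ act through quasi-isogenies which are prime to $p$ and preserve the polarization.

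\subsection{The action of Frobenius}
Choose a finite field $\F_q$ over which $X$, $A$ and all homomorphisms $A\to A^\vee$ are defined. In the Hilbert case we also ask that the action of $\cO_F$ and the torsion points used for the level structures be defined over $\F_q$. Enlarging $q$, we may assume that Frobenius acts trivially on $A[\ell^2]$ for all $\ell\in S$. It then acts on $V$ as $\exp W$ for some $W=(W_\ell)_{\ell\in S}$.

A point $x\in X_A$ can be represented by $A$ itself, with some polarization and some frame $\eta:\Q_S^n\to V$. Put
\[
W_\ell(x)=\eta_\ell^{-1}W_\ell\,\eta_\ell .
\]
Then $W_\ell(xh)=h_\ell^{-1}W_\ell(x)h_\ell$ for $h\in G$. For $m\in\widehat\Z$ let $\Fr^m$ be the corresponding element of $\operatorname{Gal}(k/\F_q)$. It acts on $X$ by a homeomorphism which commutes with $G$. It fixes $A$ with its polarizations and moves only the frame, so
\begin{equation}\label{eq:frob}
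\Fr^m(x)=x\exp(mW(x)),\qquad\text{where }\exp(mW(x))=\bigl(\exp(m_\ell W_\ell(x))\bigr)_{\ell\in S}\in G .
\end{equation}
Any closed subvariety of any $X_{K'}$ is preserved by $\Fr^m$ for all $m$ in an open subgroup of $\widehat\Z$.

\subsection{Irreducible subsets and generic sequences}
Let $Y\subset X$ be closed and irreducible, and put $Z=\varpi(Y)$. The morphism $\varpi$ is integral and flat. Hence $Z$ is closed, $\dim Y=\dim Z$, and $Y$ is an irreducible component of $\varpi^{-1}(Z)$. The group $K$ permutes these components transitively, and they are disjoint over $Z^{\sm}$. We shall use two more facts.
\begin{enumerate}[(Y1)]
\item $Y=\bigcap_{K'}YK'$, where $K'$ runs over the open subgroups of $K$.
\item A subset of $Y$ whose image is dense in $Z$ is dense in $Y$.
\end{enumerate}
The first holds for any closed subset of the inverse limit. For the second, the closure of the subset maps onto $Z$, and the generic point of $Y$ is the only point of $Y$ over the generic point of $Z$.

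Let
\[
\Sigma(Y)=\{h\in G:Yh=Y\},\qquad \Pi(Y)=\Sigma(Y)\cap K .
\]
By dimension, $Yh\subset Y$ already implies $h\in\Sigma(Y)$. With (Y1), this shows that $\Sigma(Y)$ is closed. The group $\Pi(Y)$ is the stabilizer of a connected component of $\varpi^{-1}(Z^{\sm})$, so it is the geometric monodromy group of $Z^{\sm}$.

We call a sequence in $Y(k)$ \emph{generic} if its image is generic in $Z$. Its image in any $X_{K'}$ is then generic in the image of $Y$, because that image is finite over $Z$.

\begin{lemma}\label{lem:generic}
Let $(y_i)$ be any sequence in $Y(k)$. After passing to a subsequence, there are $\kappa_i\in\Pi(Y)$ and a closed irreducible set $Y'\subset Y$ such that $(y_i\kappa_i)$ is a generic sequence in $Y'$.
\end{lemma}
\begin{proof}
Let $Z^\nu$ be the normalization of $Z$. The connected components of the $K$-torsor $Z^\nu\times_{X_K}X$ are irreducible, and they correspond to the irreducible components of $\varpi^{-1}(Z)$. Let $Y^\nu$ be the one corresponding to $Y$. It is a $\Pi(Y)$-torsor over $Z^\nu$, and it maps onto $Y$ by an equivariant closed map. Lift each $y_i$ to $y_i^\nu\in Y^\nu(k)$.

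Choose a subsequence whose image in the noetherian space $Z^\nu$ has minimal closure $Z'$. Then $Z'$ is irreducible and the image of the subsequence is generic in it. Fix an irreducible component of the preimage of $Z'$ in $Y^\nu$. It maps onto $Z'$, so it contains $y_i^\nu\kappa_i$ for suitable $\kappa_i\in\Pi(Y)$. Its image $Y'$ in $Y$ has the required property, since $Z^\nu\to Z$ is finite.
\end{proof}

\section{Auxiliary results in group theory}\label{sec:groups}

The first lemma is the form of \cite[Lemmas 4.1 and 4.2]{SZ} that we need. In our situation it has a short direct proof.

\begin{lemma}\label{lem:unip}
Let $(W_i)$ be an unbounded sequence of $n\times n$ matrices over $\Q_\ell$, all conjugate to one another. After passing to a subsequence, there are $m_i\in\Z_\ell$ with $m_i\to0$ and a nilpotent matrix $U\ne0$ such that
\[
\exp(tm_iW_i)\longrightarrow\exp(tU)\qquad\text{for every }t\in\Q_\ell .
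\]
\end{lemma}
\begin{proof}
Pass to a subsequence with $\|W_i\|\to\infty$, and choose $m_i$ so that $U_i=m_iW_i$ has norm one. We may assume that $U_i\to U\neq0$. The eigenvalues of $U_i$ have absolute value at most some $\epsilon_i\le1$ with $\epsilon_i\to0$.

For $a\ge n$, the Cayley--Hamilton theorem gives $U_i^a=\sum_{b<n}c_{a,b}U_i^b$, where $c_{a,b}$ is a homogeneous polynomial of degree $a-b$ in the eigenvalues, with integer coefficients. Hence $\|U_i^a\|\le\epsilon_i^{\,a-n+1}$, and in particular $U^n=0$. Since $|t^a/a!|\le(\ell|t|)^a$, the series for $\exp(tU_i)$ converges for large $i$, and the sum of its terms with $a\ge n$ tends to $0$. The remaining terms converge to $\exp(tU)$.
\end{proof}

Now let $Y\subset X$ be closed and irreducible, and write $\Sigma=\Sigma(Y)$ and $\Pi=\Pi(Y)$. The local system of Tate modules on $Z^{\sm}$ is pure. By Deligne \cite[1.3.9 and 3.4.1]{De}, the identity component $\mathbf M_\ell$ of the Zariski closure of the projection of $\Pi$ to $G_\ell$ is therefore semisimple. A compact Zariski dense subgroup of a semisimple $\ell$-adic group is open, and a closed subgroup of a product of pro-$\ell$ groups for distinct primes $\ell$ is the product of its projections. So $\Pi$ has an open subgroup $\prod_\ell\Pi_\ell$ with $\Pi_\ell$ open in $\mathbf M_\ell(\Q_\ell)$. Write $\fm_\ell$ for the Lie algebra of $\mathbf M_\ell$.

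Let $H_\ell$ be the group generated by the one-parameter unipotent subgroups $\{\exp(tU):t\in\Q_\ell\}$ of $G_\ell$ which are contained in $\Sigma$, and put
\[
H=H(Y)=\prod_{\ell\in S}H_\ell .
\]
This is a normal subgroup of $\Sigma$.

\begin{lemma}\label{lem:H}
There is a connected normal subgroup $\mathbf H_\ell$ of $\mathbf M_\ell$, all of whose almost simple factors are isotropic over $\Q_\ell$, such that $H_\ell=\mathbf H_\ell(\Q_\ell)^+$.
\end{lemma}
\begin{proof}
Let $u(t)=\exp(tU)$ lie in $\Sigma$. For small $t$ it lies in $\Pi_\ell$, so $U\in\fm_\ell$. Let $\mathbf M'$ be a $\Q_\ell$-almost simple factor of $\mathbf M_\ell$ in which $U$ has a non-zero component $U'$. Then $\mathbf M'$ is isotropic. Choose $\gamma\in\Pi_\ell\cap\mathbf M'(\Q_\ell)$ with $\Ad(\gamma)U'\ne U'$. The commutator
\[
\gamma u(t)\gamma^{-1}u(-t)=\gamma\exp(tU')\gamma^{-1}\exp(-tU')
\]
lies in $\Sigma\cap\mathbf M'(\Q_\ell)$ and is a non-constant polynomial in $t$. So $\Sigma\cap\mathbf M'(\Q_\ell)$ is open and unbounded.

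The group $\mathbf M'(\Q_\ell)^+$ has finite index in $\mathbf M'(\Q_\ell)$, and by a theorem of Tits its proper open subgroups are bounded \cite{Pr}. Hence $\mathbf M'(\Q_\ell)^+\subset\Sigma$. We take for $\mathbf H_\ell$ the product of all the factors $\mathbf M'$ which arise in this way.
\end{proof}

Let $\fh_\ell$ be the Lie algebra of $\mathbf H_\ell$.

\begin{lemma}\label{lem:building}
There is a compact set $C_\ell\subset\Aut(\fh_\ell)$ such that every compact subgroup of $\Aut(\fh_\ell)$ is conjugate under $\Ad(H_\ell)$ to a subset of $C_\ell$.
\end{lemma}
\begin{proof}
The group $\Aut(\fh_\ell)$ acts properly on the Bruhat--Tits building of $\mathbf H_\ell$, and each compact subgroup fixes a point \cite{Ti}. The group $\Ad(H_\ell)$ has finite index, so there is a compact set $D$ meeting all its orbits. Take $C_\ell=\{\gamma:\gamma D\cap D\neq\emptyset\}$.
\end{proof}

\section{Rigidity: proof of Theorem \ref{thm:orbit}}\label{sec:rigid}

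\subsection{Invariance of limits}
The next proposition corresponds to the invariance of limit measures in \cite[Proposition 4.3]{SZ}.

\begin{proposition}\label{prop:inv}
Let $Y\subset X$ be closed and irreducible, and let $y_i\in Y\cap X_A$ be a generic sequence in $Y$. Suppose that $m_i\to0$ in $\widehat\Z$ and that $h_i=\exp(m_iW(y_i))$ converges to $h\in G$. Then $Yh=Y$.
\end{proposition}
\begin{proof}
Fix an open subgroup $K'\subset K$. The set $YK'$ is the preimage of a subvariety of $X_{K'}$, so it is preserved by $\Fr^{m_i}$ for large $i$. By \eqref{eq:frob}, $y_ih_i=\Fr^{m_i}(y_i)\in YK'$. For large $i$ we also have $h_i^{-1}h\in K'$, and so $y_ih\in YK'$.

The closed set $YK'h^{-1}$ is invariant under $K''=K\cap hK'h^{-1}$. It is therefore the preimage of a closed subset of $X_{K''}$. It contains all but finitely many terms of a generic sequence, so it contains $Y$. Thus $Yh\subset YK'$ for every $K'$, and $Yh\subset Y$ by (Y1).
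\end{proof}

\begin{lemma}\label{lem:norm}
Let $Y\subset X$ be closed and irreducible, and let $x\in Y\cap X_A$ lie over a smooth point of $Z=\varpi(Y)$. Then $W_\ell(x)$ normalizes $\fh_\ell$ for each $\ell\in S$.
\end{lemma}
\begin{proof}
For all $m$ in an open subgroup of $\widehat\Z$, the map $\Fr^m$ preserves $Z$ and the element $\kappa=\exp(mW(x))$ lies in $K$. Both $\Fr^m(Y)$ and $Y\kappa$ are then components of $\varpi^{-1}(Z)$ through $\Fr^m(x)=x\kappa$. This point lies over $Z^{\sm}$, so the two components coincide. Since $\Fr^m$ commutes with $G$,
\[
\Sigma(Y)=\Sigma(\Fr^m(Y))=\kappa^{-1}\Sigma(Y)\kappa .
\]
Hence $\kappa$ normalizes $H(Y)$. Differentiating in $m_\ell$ gives the claim.
\end{proof}

\subsection{The dense orbit}
Theorem~\ref{thm:orbit} follows from Lemma~\ref{lem:H} and the next statement, applied to the set $\Xi\cap Z$, which is dense in $Z$.

\begin{theorem}\label{thm:tower}
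Let $X$ be either of the towers of \S\ref{sec:towers}. Let $Z\subset X_K$ be an irreducible closed subvariety and let $\Xi\subset Z\cap\varpi(X_A)$ be dense in $Z$. Let $Y$ be an irreducible component of $\varpi^{-1}(Z)$. Then there is $x\in Y$ over $\Xi\cap Z^{\sm}$ with $Y=\overline{xH(Y)}$.
\end{theorem}
\begin{proof}
Write $H=H(Y)$ and $\Pi=\Pi(Y)$. Since $k$ is countable, $Z$ has only countably many closed subsets. So there is a generic sequence $x_i\in Y$ lying over $\Xi\cap Z^{\sm}$.

\emph{Step 1: translating by $H$.} By Lemma~\ref{lem:norm}, the compact group $\exp(\Z_\ell W_\ell(x_i))$ normalizes $\fh_\ell$. By Lemma~\ref{lem:building} there are $s_i\in H$ such that, for every $\ell\in S$, the group $\exp(\Z_\ell W_\ell(x_is_i))$ acts on $\fh_\ell$ through $C_\ell$.

The points $x_is_i$ lie in $Y$, but they need not form a generic sequence. By Lemma~\ref{lem:generic}, after passing to a subsequence there are $\kappa_i\in\Pi$ such that
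\[
y_i=x_is_i\kappa_i\in X_A
\]
is generic in a closed irreducible set $Y'\subset Y$. The compact group $\Pi$ normalizes $\fh_\ell$. So after enlarging the compact set $C_\ell$, the groups $\exp(\Z_\ell W_\ell(y_i))$ still act on $\fh_\ell$ through $C_\ell$.

Since $\Pi$ normalizes $H$, we have $x_i\in y_iH\Pi$. The image of $Y'H$ in $Z$ thus contains a generic sequence, and (Y2) gives
\begin{equation}\label{eq:sweep}
Y=\overline{Y'H}.
\end{equation}

\emph{Step 2: the matrices $W_\ell(y_i)$ are bounded.} Suppose that they are unbounded for some $\ell$. Let $m_i$ and $U\ne0$ be given by Lemma~\ref{lem:unip}, and fix $t\in\Q_\ell$. For large $i$ we regard $tm_i\in\Z_\ell$ as an element of $\widehat\Z$ with zero components at the other primes. These elements tend to $0$, so Proposition~\ref{prop:inv} shows that
\[
Y'\exp(tU)=Y'.
\]
As a limit of elements of $\exp(\Z_\ell W_\ell(y_i))$, the element $\exp(tU)$ normalizes $\fh_\ell$ and acts on it through $C_\ell$. This holds for all $t\in\Q_\ell$, and a bounded polynomial is constant. Therefore $[U,\fh_\ell]=0$, and $\exp(tU)$ commutes with $H$.

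By \eqref{eq:sweep} it follows that $\exp(tU)$ preserves $Y$ for all $t$. By the definition of $H_\ell$ we get $U\in\fh_\ell$. So $U$ is a non-zero central element of a semisimple Lie algebra, which is impossible.

\emph{Step 3: conclusion.} By Step 2 there is an integer $m\ge1$ with $\exp(mW(y_i))\in K$ for all $i$. By \eqref{eq:frob}, all the points $\varpi(y_i)$ are defined over $\F_{q^m}$, so there are only finitely many of them. They form a generic sequence in $\varpi(Y')$. Hence $Y'$ is a single point $y$, and $Y=\overline{yH}$ by \eqref{eq:sweep}. Finally, $x_i\in yH\kappa$ for some $\kappa\in\Pi$, so $\overline{x_iH}=\overline{yH}\kappa=Y$.
\end{proof}

\section{Linearity of orbit closures: proof of Theorem \ref{thm:linear}}\label{sec:linear}

\subsection{The formal torus action}
Let $\Ig\to X^{\ord}$ be the Igusa tower. It parametrizes trivializations of the \'etale quotient of the $p$-divisible group, which are required to be $\cO_F$-linear in the Hilbert case. It is a torsor under a profinite group $P$. Through the polarization, the multiplicative part of the $p$-divisible group is trivialized as well. A subgroup of $G$ generated by unipotent elements acts on $\Ig$ and commutes with $P$, because it acts through polarization-preserving quasi-isogenies prime to $p$.

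Let $\mathbb T$ be the Serre--Tate torus of the trivialized, split, polarized $p$-divisible group. We recall its action on $\Ig$; see \cite{Ho} for modular curves and \cite[\S4]{CS} for a general framework.

Let $R$ be a finite local $k$-algebra and let $t\in\mathbb T(R)$. Then $t$ defines an extension $E_t$ over $R$ of the constant \'etale part by the constant multiplicative part. This extension is compatible with the polarization and the endomorphisms, and it is split modulo the maximal ideal. The universal $p$-divisible group on $\Ig_R=\Ig\times_k\operatorname{Spec}R$ is an extension of the same two groups. Its Baer sum with $E_t$ is another deformation, from $\Ig$ to $\Ig_R$, of the universal polarized $p$-divisible group.

By the Serre--Tate theorem \cite[Theorem 1.2.1]{Ka}, this sum comes from a deformation of the universal polarized abelian scheme. The level and Igusa structures are \'etale and lift uniquely. We obtain an $R$-morphism $\tau_t:\Ig_R\to\Ig_R$ which is the identity on $\Ig$. It has the following properties.
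\begin{enumerate}[(a)]
\item $\tau_{tt'}=\tau_t\tau_{t'}$, by associativity of the Baer sum.
\item $\tau_t$ commutes with the unipotent elements of $G$. Indeed, they induce isomorphisms of the trivialized $p$-divisible groups, and these carry over to the Baer sums.
\item For $\tilde y\in\Ig(k)$ over $z\in X_K(k)$, the map $t\mapsto\tau_t(\tilde y)$ is the Serre--Tate isomorphism from $\mathbb T$ to the completion $\Ig^{/\tilde y}=X_K^{/z}$. Indeed, the $p$-divisible group at $\tilde y$ is split, so the one at $\tau_t(\tilde y)$ is $E_t$.
\end{enumerate}

\subsection{Orbit closures}
Theorem~\ref{thm:linear} follows from Theorem~\ref{thm:tower} and the next proposition.

\begin{proposition}\label{prop:linear}
Let $H\subset G$ be generated by one-parameter unipotent subgroups and let $y\in X(k)$ be ordinary. Suppose that $Y=\overline{yH}$ is irreducible. Then $Z=\varpi(Y)$ is Tate-linear.
\end{proposition}
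\begin{proof}
Replacing $y$ by another point of its orbit, we may assume that $z=\varpi(y)$ is a smooth point of $Z$. The group $P$ acts transitively on the irreducible components of the preimage of $Y^{\ord}$ in $\Ig$. Let $\tilde Y$ be one of them, with its reduced structure, and let $P_0$ be its stabilizer.

The group $H$ permutes the components and commutes with $P$, so it acts through the profinite group $N_P(P_0)/P_0$. It is generated by divisible groups, so this action is trivial. Hence $\tilde Y$ is $H$-invariant. Let $\tilde y\in\tilde Y$ lie over $y$. The argument for (Y2) shows that $\tilde yH$ is dense in $\tilde Y$.

Over $Z^{\sm}$ the map $\tilde Y\to Z$ is pro-\'etale. So by (c), the completion $Z^{/z}$ is the smooth formal subscheme $\mathbb S\subset\mathbb T$ given by
\[
\mathbb S(R)=\{t\in\mathbb T(R):\tau_t(\tilde y)\in\tilde Y(R)\}.
\]
Let $t\in\mathbb S(R)$. By (b), $\tau_t(\tilde yh)=\tau_t(\tilde y)h\in\tilde Y(R)$ for all $h\in H$. Let $f$ be a local section of the ideal of $\tilde Y$. The restriction of $\tau_t^*f$ to $\tilde Y_R$ is a local section of $\cO_{\tilde Y}\otimes_kR$. Its coordinates in a $k$-basis of $R$ vanish on the dense set $\tilde yH$, and $\tilde Y$ is reduced, so they are zero. We conclude that
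\begin{equation}\label{eq:stable}
\tau_t(\tilde Y_R)\subset\tilde Y_R\qquad\text{for all }t\in\mathbb S(R).
\end{equation}

By (a) and \eqref{eq:stable}, the set $\mathbb S(R)$ is closed under multiplication. Since $\mathbb T(R)$ is a torsion group, $\mathbb S(R)$ is a subgroup. A smooth closed formal subgroup of a formal torus is a formal subtorus, so $Z^{/z}$ is a formal subtorus.

If $z'$ is any other smooth ordinary point of $Z$, lift it to $\tilde Y$. By \eqref{eq:stable} and (c), the completion $Z^{/z'}$ contains $\mathbb S$. Both are smooth of the same dimension, so they are equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The monodromy is non-trivial, so $\dim Z>0$ and the group $H$ of Theorem~\ref{thm:orbit} is non-trivial. Hence $H\supset\Sp_{2g}(\Q_\ell)$ for some $\ell\in S$. Chai \cite[Theorem 2]{Ch95} proved that the $\ell$-power Hecke orbit of an ordinary point is dense in $\cA_g$. That orbit is covered by finitely many Hecke translates of the $\Sp_{2g}(\Q_\ell)$-orbit. So $\dim Z=\dim\cA_{g,N}$.

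(b) For odd $p$, Jiang \cite[\S1.2]{Ji} proved that a Tate-linear subvariety of the ordinary locus which lies in the reduction of a product of $\mathrm{GSpin}$ Shimura varieties is special. Apply this to $Z^{\ord}$, using Theorem~\ref{thm:linear}.
\end{proof}

\section{Proof of Theorems \ref{thm:hilbert} and \ref{thm:hida}}\label{sec:apps}

We shall use the Tate conjecture for homomorphisms in characteristic $p$. Let $B,B'$ be abelian varieties over a field $L$ finitely generated over $\F_p$. Then
\begin{align}
\Hom_L(B,B')\otimes\Q_\ell&=\Hom_{\operatorname{Gal}(L^{\mathrm{sep}}/L)}(V_\ell B,V_\ell B'),\label{eq:zarhin}\\
\Hom_L(B,B')\otimes\Z_p&=\Hom_L(B[p^\infty],B'[p^\infty]).\label{eq:dejong}
\end{align}
The first is due to Zarhin and Mori (see \cite[Ch.~XII]{MB}), and the second to de Jong \cite[Theorem 2.6]{dJ}.

We first need the density of a single $\fl$-adic orbit. The argument follows Chai's treatment of Hilbert modular varieties in \cite{Ch03}. We include it because only one place above $\ell$ is available.

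\begin{lemma}\label{lem:dense}
Let $X$ be the Hilbert tower with $r=1$, and let $y\in X(k)$ be ordinary. Suppose that $Y=\overline{y\SL_2(\Q_\ell)}$ is irreducible of positive dimension. Then $Z=\varpi(Y)$ is a connected component of $X_K$.
\end{lemma}
\begin{proof}
The geometric monodromy group $\Pi(Y)$ contains $\SL_2(\Z_\ell)$. By Chebotarev's theorem, there is a smooth ordinary point $z\in Z$ whose Frobenius $\pi$ has two distinct eigenvalues in $\Q_\ell$ on $V_\fl B_z$. Then $E'=F(\pi)$ is a CM field in which $\fl$ splits, say $\fl=\mathfrak L\bar{\mathfrak L}$.

The Serre--Tate torus at $z$ is $\Hom_{\Z_p}(T\otimes_{\cO_F\otimes\Z_p}T,\widehat{\mathbb G}_m)$, where $T$ is the \'etale $p$-adic Tate module of $B_z$. We identify its rational cocharacter space with $F\otimes\Q_p$. By Proposition~\ref{prop:linear}, $Z^{/z}$ is a formal subtorus. It corresponds to a $\Q_p$-subspace $I\subset F\otimes\Q_p$, and we must show that $I$ is the whole space.

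\emph{The subspace $I$ is an ideal.} Choose $\beta\in E'$ generating a positive power of $\mathfrak L$, and put $\alpha=\beta/\bar\beta$. After replacing $\alpha$ by a power, it is a quasi-isogeny of $B_z$ which is an isomorphism away from $\fl$ and preserves the polarization and the level structure. So it defines an element of $\SL_2(\Q_\ell)$ fixing a point of $Y$ over $z$. This element preserves $Y$, and hence $Z^{/z}$. It acts on the Serre--Tate torus by $a^{\pm2}$, where $a\in(\cO_F\otimes\Z_p)^\times$ is the action of $\alpha$ on $T$. Thus $a^2I=I$.

The only prime of $E'$ at which $\alpha^2$ has positive valuation is $\mathfrak L$. So $\mathfrak L$ is the only prime of $E'$ over its restriction to $\Q(\alpha^2)$. As $E'_{\mathfrak L}=\Q_\ell$, this forces $\Q(\alpha^2)=E'$. The action on $T$ gives a surjection $E'\otimes\Q_p\to F\otimes\Q_p$. Therefore $a^2$ generates $F\otimes\Q_p$ as a $\Q_p$-algebra, and $I$ is an ideal.

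\emph{The ideal $I$ contains each factor $F_\fp$.} Suppose that it omits $F_\fp$ for some $\fp\mid p$. Let $L$ be the function field of a model of $Z$ over a finite field, and let $B/L$ be the universal abelian variety. The connected-\'etale sequence of $B[\fp^\infty]$ splits over $Z^{/z}$, and hence over the fraction field of the completed local ring at $z$. This field is a separable extension of $L$.

Over a field, the sequence splits exactly when the reduced subschemes of all the $B[\fp^m]$ are \'etale. This condition is unaffected by separable extension, so the sequence splits over $L$. The projector onto the \'etale part of $B[\fp^\infty]$ is $\cO_F$-linear and does not lie in $F\otimes\Q_p$. By \eqref{eq:dejong}, the algebra $\End_F^0(B)$ is larger than $F$. But $\End_F^0(B)\otimes_FF_\fl$ acts faithfully on $V_\fl B$ and commutes with $\SL_2(\Z_\ell)$, so it equals $F_\fl$. This is a contradiction.
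\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
Every subsequence has a further subsequence which is generic in some irreducible subvariety $Z\subset\prod_j\cM_j$. It is enough to show that any such $Z$ is the whole product. By Theorem~\ref{thm:tower}, a component $Y$ of $\varpi^{-1}(Z)$ has the form $\overline{yH}$, where $y=(y_1,\dots,y_r)$ is ordinary and $H=\mathbf H_\ell(\Q_\ell)^+\subset\SL_2(\Q_\ell)^r$.

By (i), the projection of $Z$ to each $\cM_j$ is non-constant. So the semisimple algebra $\fh_\ell$ has a non-zero projection to each factor of $\mathfrak{sl}_2(\Q_\ell)^r$, and these projections are surjective. The ideal of $\fm_\ell$ complementary to $\fh_\ell$ commutes with $\fh_\ell$, so it is zero. Thus $\fm_\ell=\fh_\ell$, and each factor $\mathfrak{sl}_2(\Q_\ell)$ is the isomorphic image of exactly one simple ideal of $\fm_\ell$.

Suppose that two factors $j\ne j'$ come from the same ideal. Let $B_j$ and $B_{j'}$ be the corresponding abelian schemes over $Z$. Then $V_\fl B_j$ and $V_\fl B_{j'}$ are isomorphic, absolutely irreducible $\fm_\ell$-modules. So on a connected finite \'etale cover $Z'$ of $Z^{\sm}$, the homomorphisms between these two local systems form a line.

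Choose a model of $Z'$ over a finite field. The Galois group of that field acts on this line by a character. Its square is trivial, since both local systems have cyclotomic determinant. After a quadratic extension of the constants, \eqref{eq:zarhin} gives a non-zero $\cO_F$-linear homomorphism $B_j\to B_{j'}$ over the function field of $Z'$. It is non-zero on $V_\fl$, because the Tate module of its image is free over $F\otimes\Q_\ell$. By irreducibility it is then an isomorphism on $V_\fl$, and hence an isogeny. It extends over a dense open subset of $Z'$. This gives isogenies $B_{j,n}\to B_{j',n}$ of a fixed degree for infinitely many $n$, contrary to (ii).

Therefore $H=\SL_2(\Q_\ell)^r$, and $Y$ contains $\prod_jy_j\SL_2(\Q_\ell)$. The closure of $y_j\SL_2(\Q_\ell)$ is the closure of the $j$-th projection of $Y$, so it is irreducible of positive dimension. By Lemma~\ref{lem:dense}, its image is $\cM_j$. Hence $Z=\prod_j\cM_j$.
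\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hida}]
The variety $B_{j,n}=A_{t_j\Lambda_n}$ is $\fl$-isogenous to $B_{j,1}$. We check the two conditions of Theorem~\ref{thm:hilbert}. Since $A$ is ordinary, $\End^0_F(A)=E$. The $\fl$-part of $\End_{\cO_F}(B_{j,n})$ is therefore $\cO_{F,\fl}+\fl^{c_n}\cO_{E,\fl}$, and this gives (i).

Suppose that (ii) fails for some $j\ne j'$. Along a subsequence there are isogenies $\phi_n:B_{j,n}\to B_{j',n}$ of bounded degree, and we view them as elements of $E^\times$. They are integral at $p$, and $\phi_nt_jt_{j'}^{-1}\Lambda_n\subset\Lambda_n$. Hence they lie in a fixed fractional ideal of $E$, they have bounded norm, and
\begin{equation}\label{eq:order}
\phi_n\,t_{j,\fl}\,t_{j',\fl}^{-1}\in\cO_{F,\fl}+\fl^{c_n}\cO_{E,\fl}.
\end{equation}
The first two properties leave only finitely many possibilities for $\phi_n$ modulo $\cO_E^\times$. As $\cO_F^\times$ has finite index in $\cO_E^\times$, we may assume that $\phi_n\in\phi\,\cO_F^\times$ for a fixed $\phi$. Then \eqref{eq:order} holds with $\phi$ in place of $\phi_n$. Letting $n\to\infty$ gives $\phi\,t_{j,\fl}t_{j',\fl}^{-1}\in F_\fl^\times$, contrary to the hypothesis on the $t_j$. So Theorem~\ref{thm:hilbert} applies and proves the first assertion.

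The variety $\prod_jV_j$ is irreducible and finite over $\prod_j\cM_j^{\ord}$. The image of a proper closed subset is therefore a proper closed subset, and any lift of a generic sequence is generic. Finally, if $\sum_jf_j(v_{j,n})=0$ for infinitely many $n$, then $\sum_jf_j(v_j)$ vanishes identically on $\prod_jV_j$. Varying one coordinate at a time shows that each $f_j$ is constant.
\end{proof}

\end{document}
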